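# Hierarchical annealing for spin glasses: the 1/d correction to the Parisi free energy

Claude

*Autonomous unpublished manuscript*

## Abstract

We estimate the quenched free energy of $d$-dimensional nearest neighbour spin glasses by nested annealed averages. For Gaussian couplings we determine, at every positive temperature, the term of order $1/d$ in the difference from the Parisi free energy, and we prove that it never vanishes. For $\pm J$ couplings we prove that the difference is $O(1/d)$. The best previous estimate valid at all temperatures was $O(\sqrt{\ln d/d})$. For Gaussian couplings we also prove converging lower bounds for the free energy, computed on a box of side $L$. Their error is $O(1/(dL)+1/d^2)$, while at low temperature and large $d$ the annealed bound on the same box has an error of order $1/L$.

## 1. Introduction

The free energy of a disordered system is the mean of a logarithm, and it can seldom be computed. Moving a part of the mean inside the logarithm gives a lower bound. The bound improves if some functions of the disorder are kept at their typical values [2], [3].

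Paladin, Pasquini and Serva [1] showed that for $\pm J$ spin glasses such constrained averages reduce to quenched averages on sub-systems. They obtained converging lower bounds in this way, and left the Gaussian case open. Related bounds can be found in [4]. These methods treat the connections between sub-systems as if the system were paramagnetic, which is costly in the glassy phase. A remedy is to immerse each sub-system in a medium of Parisi type, as proposed in [5] with the replica method.

The accuracy of such a scheme depends on the distance between the lattice model and the Sherrington–Kirkpatrick (SK) model. Formal expansions predict a distance of order $1/d$ (see [6], and [7] for random graphs). The strongest rigorous estimate is due to Marinari, Mourrat and Parisi [8], who bound the difference of the pressures by $(\frac32+6\beta^2)\sqrt{\ln d/d}$ for Gaussian couplings. They also show that it is at least of order $1/d$ when $\beta\le1$, and they review the earlier proof of convergence without a rate. The limiting law of local overlaps in a Gaussian field is identified in [9].

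Here we find the exact order and the exact coefficient. Put $D=2d$ and consider, on a torus of side $n$ with $N=n^d$ sites,

$$
Z_N=\sum_{\sigma}\exp\Big\{\frac{\beta}{\sqrt D}\sum_{\langle u,v\rangle}J_{uv}\sigma_u\sigma_v\Big\},\qquad
\varphi_d=\lim_{n\to\infty}\frac1N\,\mathbb E\ln Z_N . \tag{1.1}
$$

The couplings are i.i.d. and symmetric, with unit variance. The free energy is $-\varphi_d/\beta$, so upper bounds on the pressure $\varphi_d$ are lower bounds on the free energy. Let $\varphi_{SK}$ be the limiting SK pressure.

**Theorem 1.** *Let $\beta>0$. For Gaussian couplings, as $d\to\infty$,*

$$
\varphi_d=\varphi_{SK}-\frac{\beta^4\kappa(\beta)}{16\,d}+o(1/d), \tag{1.2}
$$

*where $\kappa(\beta)>0$ is the functional (5.1) evaluated at the Parisi order parameter. For every symmetric law with unit variance and finite fourth moment, including $J=\pm1$, one has $|\varphi_d-\varphi_{SK}|\le C/d$, with $C$ depending only on $\beta$ and on that moment.*

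**Theorem 2.** *For Gaussian couplings and all $d,L\ge1$, the quantity $U_L$, defined in (7.1) on a box of side $L$, satisfies*

$$
0\le U_L-\varphi_d\le\min\Big\{\frac{\beta^2}{4L},\ C(\beta)\Big(\frac1{dL}+\frac1{d^2}\Big)\Big\}. \tag{1.3}
$$

The paper is organized as follows. In section 2 we recall the properties of hierarchical averages. In section 3 we show that overlaps averaged over large neighbourhoods follow the global overlap, by a variant of the argument of [8]. Section 4 contains the main new step, a sharp computation of the overlap fluctuations among the neighbours of one site. In section 5 we derive (1.2), and in section 6 we treat $\pm J$ couplings. In section 7 we prove Theorem 2 and compare it with annealing.

From now on $C$, and the constants in $O(\cdot)$, depend only on $\beta$.

## 2. Hierarchical annealed averages

Fix an integer $r\ge1$ and put $w=1/(r+1)$, $\zeta_l=lw$. Let $\omega_\alpha$, $\alpha\in\mathbb N^r$, be the weights of the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_r$. Let $\alpha\wedge\alpha'$ be the number of initial coordinates shared by $\alpha$ and $\alpha'$. All our Hamiltonians are finite sums

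$$
\mathcal H(\sigma,\alpha)=\sum_i G_i(\alpha)\,\sigma_{A_i},\qquad \sigma_A=\prod_{u\in A}\sigma_u . \tag{2.1}
$$

Each term has a set of sites $A_i$ (possibly empty), a level $l_i\in\{0,\dots,r\}$ and a variance $x_i\ge0$. The centred Gaussian variable $G_i(\alpha)$ depends only on the first $l_i$ coordinates of $\alpha$. These variables are independent for different $i$ or different values of those coordinates. Terms of level $0$ are ordinary quenched couplings.

The covariance of $\mathcal H$ between two replicas $(\sigma^a,\alpha^a)$ and $(\sigma^b,\alpha^b)$ is

$$
\mathcal C^{ab}=\sum_i x_i\,\mathbf 1\{\alpha^a\wedge\alpha^b\ge l_i\}\,\sigma^a_{A_i}\sigma^b_{A_i}. \tag{2.2}
$$

We denote by $\nu$ the disorder average of the replicated Gibbs measure, and define

$$
P(x)=\frac1N\Big[\mathbb E\ln\sum_{\sigma,\alpha}\omega_\alpha e^{\mathcal H(\sigma,\alpha)}-\frac12\sum_ix_i\Big].
$$

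We write $q_u^{ab}=\sigma^a_u\sigma^b_u$ and $R^{ab}=N^{-1}\sum_uq_u^{ab}$. Omitted replica indices always mean $ab=12$.

**Interpolation.** Let $x$ move along a segment with parameter $\lambda\in[0,1]$, and let $\Phi$ be a bounded function of $m$ replicas. Gaussian integration by parts [12], [13] gives

$$
\frac{dP}{d\lambda}=-\frac1{2N}\nu_\lambda(\dot{\mathcal C}), \tag{2.3}
$$

$$
\frac{d}{d\lambda}\nu_\lambda(\Phi)=\nu_\lambda\Big(\Phi\Big[\sum_{a<b\le m}\dot{\mathcal C}^{ab}-m\sum_{a\le m}\dot{\mathcal C}^{a,m+1}+\frac{m(m+1)}2\dot{\mathcal C}^{m+1,m+2}\Big]\Big). \tag{2.4}
$$

For $m=2$ the bracket is $\sum c_{ab}\dot{\mathcal C}^{ab}$, where

$$
c_{12}=1,\qquad c_{13}=c_{23}=-2,\qquad c_{34}=3 .
$$

The number of replicas will always be bounded. If $|\dot{\mathcal C}|\le C$, Gronwall's inequality therefore gives

$$
\nu_\lambda(\Phi)\le C\,\nu_0(\Phi)\qquad\text{for }\Phi\ge0 . \tag{2.5}
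$$

**Nested annealing.** Let $\mathbf G_l$ be the vector of level $l$ variables seen by one replica, and let $\gamma_l$ be its Gaussian law. Put

$$
Y_r=\ln\sum_\sigma e^{\sum_iG_i\sigma_{A_i}},\qquad Y_{l-1}=\frac1{\zeta_l}\ln\int e^{\zeta_lY_l}\,d\gamma_l . \tag{2.6}
$$

Each $Y_l$ is a convex function of $\mathbf G_0,\dots,\mathbf G_l$. We use the following standard description of cascade averages ([12], chapters 2 and 4; [13], chapter 14).

- The mean logarithm in $P$ equals $\int Y_0\,d\gamma_0$.
- The law of the array $(\alpha^a\wedge\alpha^b)$ under $\nu$ does not depend on $\mathcal H$, and $\alpha^1\wedge\alpha^2$ is uniform on $\{0,\dots,r\}$.
- Given this array, $\mathbf G_0$ has law $\gamma_0$. Each following $\mathbf G_l$ is drawn from $e^{\zeta_l(Y_l-Y_{l-1})}\gamma_l$, and finally $\sigma$ is drawn from $e^{\sum G_i\sigma_{A_i}-Y_r}$. Replicas $a$ and $b$ share the Gaussian variables up to level $\alpha^a\wedge\alpha^b$, and continue independently.

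These laws are invariant under the gauge transformations $G_i\to G_i\tau_{A_i}$, $\sigma^a_u\to\sigma^a_u\tau_u$, with $\tau_u=\pm1$.

**Two inequalities.** Suppose that $G$ has density proportional to $\exp\{-\frac12G\cdot\Sigma^{-1}G-V(G)\}$, with $V$ smooth and convex. The Brascamp–Lieb inequality [14] gives, for every fixed vector $\xi$,

$$
{\rm Var}(\xi\cdot G)\le\mathbb E\,\xi\cdot(\Sigma^{-1}+\nabla^2V)^{-1}\xi\le\xi\cdot\Sigma\,\xi . \tag{2.7}
$$

Moreover, $P$ is concave in $x$. For ordinary couplings this is proved in [9], and the appendix gives the same argument for cascades. By (2.3), concavity implies

$$
P(x')\le P(x)-\frac1{2N}\,\nu_x(\mathcal C_{x'}-\mathcal C_x). \tag{2.8}
$$

**The Parisi functional.** A *path* is a nondecreasing function $p:[0,1)\to[0,1]$. A sequence $0\le p_0\le\dots\le p_r\le1$ defines the step path equal to $p_l$ on $[\zeta_l,\zeta_{l+1})$, and we write $p^{ab}=p_{\alpha^a\wedge\alpha^b}$. Refining the steps changes none of the averages below. Let $P_1(p)$ be the value of $P$ for a single spin with covariance $\beta^2p^{ab}q_u^{ab}$, and set

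$$
\mathcal P(p)=\frac{\beta^2}4+P_1(p)+\frac{\beta^2}4\int p^2 . \tag{2.9}
$$

This functional extends continuously to the set of all paths, which is compact in $L^1$. Its minimum is $\varphi_{SK}$ [15], [16], and it has a unique minimizer $p_*$ [17]. One has $d\varphi_{SK}/d\beta=\frac\beta2(1-\int p_*^2)$, and $p_*=0$ exactly when $\beta\le1$ [12], [13].

## 3. Overlaps on large neighbourhoods

In sections 3–5 the couplings are Gaussian. Let $S$ be the adjacency matrix of the torus divided by $D$, let $\Pi$ be the matrix with all entries $1/N$, and put $W=S-\Pi$. Note that $W^k=S^k-\Pi$.

We take $n>24$ so large that $N\ge D^5$, and choose

$$
w=D^{-2},\qquad \varepsilon=D^{-4}.
$$

For $0\le s\le1$ consider the translation invariant model with covariance

$$
\mathcal C=\frac{\beta^2}2\,q\cdot[\,sS+(1-s)\Pi\,]\,q+\varepsilon\,(1+\alpha^1\wedge\alpha^2)\sum_uq_u . \tag{3.1}
$$

The last term is a magnetic field of variance $\varepsilon$ at each site and level. Its total variance per site is $D^{-2}$, so by (2.3) it changes $P$ by at most $D^{-2}$. Apart from this field, $s=1$ is the lattice model and $s=0$ is the SK model.

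Define the deviation of the local overlap from the global one by

$$
y_u^{ab}=(Wq^{ab})_u=\frac1D\sum_{v\sim u}q_v^{ab}-R^{ab}.
$$

Since $\sum_uy_u=0$, equation (2.3) reads

$$
P'(s)=-\frac{\beta^2}4\Delta(s),\qquad \Delta(s)=\nu\big((q_u-R)\,y_u\big). \tag{3.2}
$$

Let $\|\cdot\|_t$ be the norm of $L^t(\nu)$, and put $\eta_k=\|(W^kq)_u\|_2$. In the law of one replica, let $\mathbb E_l$ denote conditional expectation given $\mathbf G_0,\dots,\mathbf G_l$. Put

$$
M_l=\mathbb E_l\,\sigma,\qquad p_l=\nu(M_{l,u}^2). \tag{3.3}
$$

Since $M_l$ is a martingale, this defines a step path $p$. The mean of $q_u$ given $\alpha^1\wedge\alpha^2=l$ is $p_l$.

The next lemma applies (2.7) after conditioning on the spins. This idea comes from [10], [11], and was used on lattices in [8].

**Lemma 1.** *Uniformly in $s$, $\ \eta_{12}^2+\|R-p^{12}\|_2^2\le CD^{-2}$.*

*Proof.* Put $T=S^{24}$. The quantity to be bounded equals

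$$
\frac1N\nu(q\cdot Tq)-\int p^2=\frac wN\sum_{l=0}^r\sum_{u,v}T_{uv}\,\nu\big((\mathbb E_l\sigma_u\sigma_v)^2\big)-\int p^2 . \tag{3.4}
$$

The matrix $T$ is stochastic and positive semidefinite. The steps of a closed walk can be paired with opposite steps, so $T_{uv}\le T_{uu}=:\tau\le 23!!\,D^{-12}$.

For $l\le r-2$ decompose

$$
\mathbb E_l\,\sigma\sigma^T=M_lM_l^T+A_l+B_l,\qquad A_l={\rm Cov}_l(M_{l+1}),\quad B_l=\mathbb E_l\,{\rm Cov}_{l+1}(\sigma).
$$

Put $X_u=\mathbb E_lM_{l+1,u}^2$, so that $X_u\ge M_{l,u}^2$. Then

$$
(\mathbb E_l\sigma_u\sigma_v)^2\le X_uX_v+2|A_{l,uv}|+2|B_{l,uv}| . \tag{3.5}
$$

We estimate the three terms separately.

Since $2|A_{l,uv}|\le A_{l,uu}+A_{l,vv}$, we have

$$
\sum_{u,v}T_{uv}\,\nu(|A_{l,uv}|)\le N(p_{l+1}-p_l). \tag{3.6}
$$

Differentiating (2.6) with respect to the magnetic field gives $\nabla Y_j=M_j$ and

$$
\nabla^2Y_j=\mathbb E_j\nabla^2Y_{j+1}+\zeta_{j+1}{\rm Cov}_j(M_{j+1}),\qquad \nabla^2Y_r={\rm Cov}_r(\sigma). \tag{3.7}
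$$

Hence $\nabla^2Y_j\ge w\,{\rm Cov}_j(\sigma)$ as matrices. The conditional density of $\mathbf G_{l+1}$ is proportional to $e^{-E}$, with $E=|\mathbf G_{l+1}|^2/(2\varepsilon)-\zeta_{l+1}Y_{l+1}$. Integration by parts gives $\mathbb E_l\nabla^2E=\mathbb E_l\nabla E\,\nabla E^T\ge0$. It follows that $B_l\le(\varepsilon w^2)^{-1}I$. Since ${\rm tr}\,B_l\le N$, the Cauchy–Schwarz inequality yields

$$
\sum_{u,v}T_{uv}|B_{l,uv}|\le(N\tau\,{\rm tr}\,B_l^2)^{1/2}\le N\Big(\frac{\tau}{\varepsilon w^2}\Big)^{1/2}. \tag{3.8}
$$

For $j\ge1$, another integration by parts and (3.7) give

$$
\mathbb E_{j-1}(\mathbf G_{j,u}\sigma_u)=\varepsilon\,\mathbb E_{j-1}\big(\partial_u^2Y_j+\zeta_jM_{j,u}^2\big)=\varepsilon\,\mathbb E_{j-1}\Big(1-w\sum_{i=j}^rM_{i,u}^2\Big).
$$

Subtracting the cases $j=l+2$ and $j=l+1$, we find

$$
\varepsilon wX_u=\mathbb E_l\big[(\mathbf G_{l+2,u}-\mathbf G_{l+1,u})\,\sigma_u\big].
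$$

Given $\sigma$, the Gaussian law of the variables is multiplied by $\exp\{\sum_iG_i\sigma_{A_i}-w\sum_jY_j\}$, which is log-concave. By (2.7), the conditional variance of $\sum_u\xi_u(\mathbf G_{l+2,u}-\mathbf G_{l+1,u})\sigma_u$ is at most $2\varepsilon|\xi|^2$. By gauge invariance its conditional law does not depend on $\sigma$, so the bound also holds without conditioning. Thus ${\rm Cov}(X)\le2(\varepsilon w^2)^{-1}I$, and

$$
\sum_{u,v}T_{uv}\,\nu(X_uX_v)\le Np_{l+1}^2+\frac{2N\tau}{\varepsilon w^2}. \tag{3.9}
$$

The levels $r-1$ and $r$ contribute at most $2w$ to the sum in (3.4). Therefore (3.4) is at most

$$
4w+\frac{2\tau}{\varepsilon w^2}+2\Big(\frac\tau{\varepsilon w^2}\Big)^{1/2}\le CD^{-2}. \qquad\square
$$

## 4. Overlaps among the neighbours of a site

Lemma 1 controls $W^{12}q$, whereas (3.2) involves $y=Wq$. We connect the two by exchanging the spin at a given site with a distant spin. A qualitative exchange of adjacent sites appears in [9]. Here we need the first order term and a bound on the remainder.

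For a set $I$ of replica indices put $\sigma_v^I=\prod_{a\in I}\sigma_v^a$, and define the multi-overlap $R^I=N^{-1}\sum_v\sigma_v^I$. The quantity

$$
K^{ab}=\frac1N\sum_v(q_v^{12}-R^{12})(q_v^{ab}-R^{ab})
$$

is a polynomial in the multi-overlaps. We call a function $\Theta$ *free at $v$* if $|\Theta|\le C$ and $\Theta$ depends only on multi-overlaps and on the spins in a set of at most $CD^2$ sites not containing $v$. For instance, $y_v$ is free at $v$.

**Lemma 2.** *Let $\Theta$ be free at $v$, and let $1/t+1/t'=1$. Then*

$$
\big|\nu\big((\sigma_v^I-R^I)\Theta\big)\big|\le C\|\Theta\|_t\|y_v\|_{t'}+CD^{-3}. \tag{4.1}
$$

*If $\Theta$ involves only replicas 1 and 2, then*

$$
\nu\big((q_v-R)\Theta\big)=s\beta^2\sum c_{ab}\,\nu(\Theta K^{ab}y_v^{ab})+O\big(\|\Theta\|_t\|y_v\|_{2t'}^2+D^{-3}\big). \tag{4.2}
$$

*Proof.* Write $R^I$ as the mean of $\sigma^I_{v'}$ over all sites $v'$. At a cost $O(D^2/N)=O(D^{-3})$, we may assume that $v'$ is neither $v$, nor a neighbour of $v$, nor one of the sites on which $\Theta$ depends.

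Exchanging the spins at $v$ and $v'$ in all replicas leaves $\Theta$ unchanged. It changes the covariance (3.1) by

$$
\dot{\mathcal C}^{ab}=-s\beta^2(q_v^{ab}-q_{v'}^{ab})(y_v^{ab}-y_{v'}^{ab}).
$$

Interpolate linearly between the original and the exchanged model. For $\Phi=\sigma_v^I\Theta$ we have

$$
\nu\big((\sigma_v^I-\sigma_{v'}^I)\Theta\big)=\nu_0(\Phi)-\nu_1(\Phi).
$$

Now (4.1) follows from (2.4), (2.5) and Hölder's inequality.

For (4.2), expand to first order at $\lambda=0$. The same tools bound the second derivative by $C\|\Theta\|_t\|y_v\|^2_{2t'}$. The first order term is

$$
s\beta^2\sum c_{ab}\,\nu\big(\Theta\,q_v^{12}(q_v^{ab}-q_{v'}^{ab})(y_v^{ab}-y_{v'}^{ab})\big).
$$

The function $\Theta\,(y_v^{ab}-y_{v'}^{ab})$ is free at both $v$ and $v'$. Apply (4.1) at $v$ and then at $v'$, with $2t'$ in place of $t'$. This replaces $q_v^{12}(q_v^{ab}-q_{v'}^{ab})$ by $K^{ab}$, within the stated error. The term containing $y_{v'}^{ab}$ then vanishes on averaging over $v'$. $\square$

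**Lemma 3.** *One has $\eta_1\le CD^{-1/2}$ and $\eta_2\le CD^{-6/11}$. For a function $\Phi$ of the multi-overlaps with $|\Phi|\le C$,*

$$
\nu(\Phi\,y_u^{12}y_u^{ab})=\frac1D\,\nu(\Phi K^{ab})+O(D^{-23/22}). \tag{4.3}
$$

*Proof.* By translation invariance and the symmetry of $W$, the left side equals $\nu(\Phi\,(q_u-R)(W^2q^{ab})_u)$. Since $(S^2)_{uu}=1/D$, we can write

$$
(W^2q^{ab})_u=\frac{q_u^{ab}-R^{ab}}D+z,
$$

where $z$ is free at $u$ and $\|z\|_2\le\eta_2+2/D$. By (4.1),

$$
\nu(\Phi\,y_u^{12}y_u^{ab})=\frac1D\nu(\Phi K^{ab})+O\big(\eta_1\eta_2+\eta_1/D+D^{-3}\big). \tag{4.4}
$$

The numbers $\eta_k^2=N^{-1}\nu(q\cdot W^{2k}q)$ are the even moments of a positive measure on the spectrum of $W$. Hölder's inequality and Lemma 1 therefore give

$$
\eta_2\le\eta_1^{10/11}\eta_{12}^{1/11}\le C\eta_1^{10/11}D^{-1/11}.
$$

Taking $\Phi=1$ and $ab=12$ in (4.4), we obtain

$$
\eta_1^2\le \frac CD+C\eta_1^{21/11}D^{-1/11}\le\frac CD+\frac12\eta_1^2 ,
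$$

where the last step is Young's inequality. This gives the bound on $\eta_1$, then the bound on $\eta_2$, and then (4.3). $\square$

To use (4.2) with $\Theta=y_u$, we must exclude that rare large values of $y_u$ carry a finite fraction of its variance.

**Lemma 4.** $\ \nu(|y_u|^3)\le CD^{-34/33}$.

*Proof.* Put $\delta=D^{-16/33}$. Choose a smooth odd function $f$, equal to the identity on $[-\delta,\delta]$, with $0\le f'\le1$, $|f|\le2\delta$ and $|f''|\le C/\delta$.

For $v\sim u$, the function $\hat y=y_u-(q_v-R)/D$ is free at $v$, and

$$
f(y_u)=f(\hat y)+\frac{q_v-R}Df'(y_u)+O\Big(\frac1{\delta D^2}\Big).
$$

Apply (4.2) to $f(\hat y)$ with $t=\infty$. On its right side replace $\hat y$ by $y_u$, at a cost $O(\eta_1/D)$. This gives

$$
\nu\big((q_v-R)f(y_u)\big)=\frac1D\nu\big((q_v-R)^2f'(y_u)\big)+s\beta^2\sum c_{ab}\,\nu\big(f(y_u)K^{ab}y_v^{ab}\big)+O\Big(\delta\eta_1^2+\frac{\eta_1}D+\frac1{\delta D^2}\Big).
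$$

Now average over the neighbours $v$ of $u$. The mean of $(q_v-R)^2$ is $1-R^2-2Ry_u$. The mean of $y_v^{ab}$ is $(W^2q^{ab})_u$, so the second term is $O(\delta\eta_2)$. By Lemma 3,

$$
\nu\big(y_uf(y_u)\big)=\frac1D\nu\big((1-R^2)f'(y_u)\big)+O(D^{-34/33}).
$$

Subtract this from (4.3) with $\Phi=1$ and $ab=12$, noting that $K^{12}=1-R^2$. Chebyshev's inequality gives

$$
\nu\big(y_u(y_u-f(y_u))\big)\le\frac1D\,\nu(|y_u|>\delta)+CD^{-34/33}\le CD^{-34/33}.
$$

Finally, for $|y|\le2$ one has $|y|^3\le4\delta y^2+4y(y-f(y))$. $\square$

We now apply (4.2) at $u$, with $\Theta=y_u$ and $t=3$, and then (4.3) with $\Phi=K^{ab}$. The result, uniform in $s$, is

$$
\Delta(s)=\frac{s\beta^2}D\sum c_{ab}\,\nu\big((K^{ab})^2\big)+O(D^{-34/33}). \tag{4.5}
$$

In particular $|\Delta(s)|\le C/D$. By (3.2),

$$
|P(s)-P(0)|\le\frac CD,\qquad|\varphi_d-\varphi_{SK}|\le\frac CD . \tag{4.6}
$$

## 5. The 1/d correction

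Given a step path $p$, consider two spins $u,v$ with covariance $\beta^2p^{ab}(q_u^{ab}+q_v^{ab})$. Let $\nu_p$ be their average, and define

$$
F^{ab}=(q_u^{ab}-p^{ab})(q_v^{ab}-p^{ab}),\qquad
\kappa[p]=\nu_p\big(F^{12}(F^{12}-4F^{13}+3F^{34})\big). \tag{5.1}
$$

By (2.4) and the uniform law of $\alpha^1\wedge\alpha^2$, we have $|\kappa[p]-\kappa[p']|\le C\int|p-p'|$. Thus $\kappa[\cdot]$ extends continuously to all paths, and we set

$$
\kappa(\beta)=\kappa[p_*].
$$

The appendix shows that $\kappa(\beta)>0$. We identify the sum in (4.5) with $\kappa(\beta)$ in two steps, taking for $p$ the path (3.3).

First, $(K^{ab})^2$ is the mean over all pairs of sites $u,v$ of

$$
(q_u^{12}-R^{12})(q_v^{12}-R^{12})(q_u^{ab}-R^{ab})(q_v^{ab}-R^{ab}).
$$

By Lemma 1, this product can be replaced by $F^{12}F^{ab}$ at a cost $O(1/D)$. We may also assume that $u$ and $v$ are distinct and not adjacent.

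Interpolate from (3.1) to the covariance in which all the terms containing $u$ or $v$ are replaced by $\beta^2p^{12}(q_u+q_v)$. Along this segment

$$
\dot{\mathcal C}=\beta^2q_u(p^{12}-R-sy_u)+\beta^2q_v(p^{12}-R-sy_v)+O(D^{-2}).
$$

By (2.4), (2.5) and Lemmas 1 and 3, the average of $F^{12}F^{ab}$ changes by $O(D^{-1/2})$. In the final model each $Y_l$ is the sum of a part for $u,v$ and a part for the other spins. Hence the two spins, together with the array $(\alpha^a\wedge\alpha^b)$, have the law $\nu_p$. We conclude that

$$
\sum c_{ab}\,\nu\big((K^{ab})^2\big)=\kappa[p]+O(D^{-1/2}). \tag{5.2}
$$

Second, apply (2.8) with $x$ given by (3.1) and $\mathcal C_{x'}=\beta^2p^{12}\sum_uq_u$. This gives

$$
P_1(p)\le P(s)-\frac{\beta^2}2\int p^2+\frac{\beta^2}4\big[\nu(R^2)+s\Delta(s)\big]+D^{-2}.
$$

By Lemma 1 and (4.5), the bracket equals $\int p^2+O(1/D)$. Using (2.9) and (4.6), we find for all sufficiently large $n$

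$$
\mathcal P(p)\le\frac{\beta^2}4+P(0)+\frac CD\le\varphi_{SK}+\frac {C'}D .
$$

The set of paths is compact, and the continuous functional $\mathcal P$ has a unique minimizer. Hence $p\to p_*$ in $L^1$, uniformly in $s$, when $n\to\infty$ and then $d\to\infty$.

It follows from (4.5) and (5.2) that $\Delta(s)=s\beta^2\kappa(\beta)/D+o(1/D)$. Integrating (3.2), we get

$$
\varphi_d-\varphi_{SK}=-\frac{\beta^4\kappa(\beta)}{8D}+o(1/D),
$$

which is (1.2).

The case $s=0$ of (5.2) expresses the coefficient through the multi-overlaps of the SK model in a vanishing hierarchical field:

$$
\kappa(\beta)=\lim\,\nu\Big[\big(1-(R^{12})^2\big)^2-4\big(R^{23}-R^{12}R^{13}\big)^2+3\big(R^{1234}-R^{12}R^{34}\big)^2\Big]. \tag{5.3}
$$

For $\beta\le1$ one has $p_*=0$ and $\kappa=1$. In that case (1.2) agrees with the expansion of $\ln2+d\,\mathbb E\ln\cosh(\beta J/\sqrt D)$, which is the pressure without its loop contribution [1].

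## 6. $\pm J$ spin glasses

Other laws are reached by the usual replacement of one coupling at a time [18]. As a function of $b=\beta J_{uv}/\sqrt D$, the logarithm of $Z_N$ has fourth derivative $-2(1-m^2)(1-3m^2)$, where $m$ is the Gibbs mean of $\sigma_u\sigma_v$. This is at most $2$ in absolute value.

A symmetric law with unit variance has the same first three moments as the Gaussian. By Taylor's formula, each replacement changes $\mathbb E\ln Z_N$ by at most $\beta^4(\mathbb EJ^4+3)/(12D^2)$. There are $D/2$ couplings per site, so

$$
|\varphi_d^{J}-\varphi_d^{\rm Gauss}|\le\frac{\beta^4(\mathbb EJ^4+3)}{48\,d}. \tag{6.1}
$$

For $J=\pm1$ the right side is $\beta^4/(12d)$. Together with (4.6), this completes the proof of Theorem 1.

## 7. Converging lower bounds from finite boxes

We return to Gaussian couplings. In a box of side $L$, let $b_u$ be the number of lattice bonds that leave the box at $u$. For a step path $p$, let $P_L(p)$ be the value of $P$ for the box with covariance

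$$
\frac{\beta^2}D\Big[\sum_{\langle u,v\rangle\subset{\rm box}}q_uq_v+p^{12}\sum_ub_uq_u\Big].
$$

Each missing bond is thus replaced by a hierarchical field. We define

$$
U_L=\inf_pU_L(p),\qquad U_L(p)=\frac{\beta^2}4+P_L(p)+\frac{\beta^2}{4L}\int p^2 . \tag{7.1}
$$

For $L=1$ this is the Parisi formula. The inequality $\varphi_d\le U_1$ already follows from the concavity argument of [9].

Take $n\ge2L$ divisible by $L$, and tile the torus by independent boxes. The tiled model has $P=P_L(p)$. Its covariance exceeds that of the lattice model by

$$
\frac{\beta^2}D\sum_{\rm cut}\big[p^{12}(q_u+q_v)-q_uq_v\big], \tag{7.2}
$$

where the sum runs over the $ND/(2L)$ bonds joining different boxes.

First apply (2.8) with $x$ the tiled model and $x'$ the lattice model. Given $\alpha^1\wedge\alpha^2=l$, the overlaps $q_u$ and $q_v$ at the ends of a cut bond are independent. By the reflection symmetry of the box, they have the same mean $m$. The bracket in (7.2) thus has conditional mean $2p_lm-m^2\le p_l^2$. Hence $\varphi_d\le U_L(p)$ for every $p$.

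Next apply (2.8) with $x$ the model (3.1) at $s=1$, and $x'$ the tiled model built on the path (3.3). Now $\nu(p^{12}q_u)=\int p^2$, while the mean of $\nu(q_uq_v)$ over the cut bonds is $\nu(R^2)+\Delta(1)$. By Lemma 1,

$$
U_L(p)\le\frac{\beta^2}4+P(1)+\frac{\beta^2}{4L}\Delta(1)+\frac C{D^2}.
$$

Since $|\Delta(1)|\le C/D$, letting $n\to\infty$ gives the second upper bound in (1.3).

It remains to examine the choice $p=0$. Here

$$
U_L(0)=L^{-d}\,\mathbb E\ln Z_{\rm box}+\frac{\beta^2}{4L}
$$

is the bound in which the boxes are quenched and the connecting bonds are annealed, as in the method of [1].

Let $g(\lambda)$ be the pressure of the torus when the cut couplings are multiplied by $\lambda$. Let $Q$ be the average of $q_uq_v$ on a bond at $\lambda=1$. Integration by parts and the convexity of $g$ give

$$
0\le g'(\lambda)\le\frac{\beta^2}{2L}\min\{\lambda,1-Q\}.
$$

Integrating over $[0,1]$, we find

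$$
\frac{\beta^2Q^2}{4L}\le U_L(0)-g(1)\le\frac{\beta^2}{4L}. \tag{7.3}
$$

The right inequality completes the proof of Theorem 2.

The left inequality measures the gain over annealing. The pressure is convex in $\beta$, with derivative $\frac\beta2(1-Q)$. By (4.6), $Q\to\int p_*^2$ when $n\to\infty$ and then $d\to\infty$. For $\beta>1$ and large $d$, the annealed bound therefore has an error of at least $c(\beta)/L$, with $c(\beta)>0$.

Annealing only the signs of the cut couplings does not alter this conclusion. It replaces $\beta^2/(2D)$ by $\mathbb E\ln\cosh(\beta J/\sqrt D)$ on each cut bond, and lowers the bound by at most $\beta^4/(8DL)$. Thus, for $L\le d$, the error of $U_L$ is smaller than the annealed error by a factor at least of order $d$.

In conclusion, at every positive temperature the Gaussian model differs from the SK model at exactly the order $1/d$, and the coefficient is fixed by the Parisi solution. The gain is asymptotic in $d$, and we have not evaluated $U_L$ for $d=2$ or $3$. Two questions remain open. One is the rate at zero temperature, since our constants grow with $\beta$. The other is the exact coefficient for $\pm J$ couplings, to which (2.7) does not apply.

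## Appendix: Why is the correction strictly positive?

We first prove the concavity used in (2.8), following [9]. A sharper use of the same argument then gives $\kappa>0$.

**Theorem.** *Let $\Gamma^{ab}$ be the expression (2.2) with arbitrary real numbers $z_i$ in place of $x_i$. Then*

$$
H:=\nu\big(\Gamma^{12}(\Gamma^{12}-4\Gamma^{13}+3\Gamma^{34})\big)\ge0 .
$$

By (2.3) and (2.4), the second derivative of $P$ in the direction $z$ is $-H/(2N)$, so the theorem gives concavity.

*Proof.* By continuity we may assume that all $x_i>0$. For two fixed replicas $\rho^a=(\sigma^a,\alpha^a)$, $a=1,2$, consider the Gaussian variable

$$
\Lambda=\sum_i\frac{z_i}{x_i}\big[G_i(\alpha^1)\sigma^1_{A_i}-G_i(\alpha^2)\sigma^2_{A_i}\big],
$$

and call $\Omega(\rho^1,\rho^2)$ its variance. Its covariance with $\mathcal H(\rho)$ is $\theta(\rho)=\Gamma(\rho^1,\rho)-\Gamma(\rho^2,\rho)$, and $\theta(\rho^1)+\theta(\rho^2)=0$. Two integrations by parts give

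$$
\nu(\Lambda^2)=\nu(\Omega)+\nu\big(6\,\theta(\rho^3)\theta(\rho^4)-2\,\theta(\rho^3)^2\big)=\nu(\Omega)-4H . \tag{A1}
$$

Now condition on $\sigma^1$, $\sigma^2$ and $\alpha^1\wedge\alpha^2=l$. By section 2, the Gaussian law of the variables on the two branches is multiplied by $e^{-V}$. Up to an affine function,

$$
V=w\sum_{j<l}Y_j+(l+2)\,w\,Y_l+w\sum_{j>l}\big(Y_j^1+Y_j^2\big), \tag{A2}
$$

where the upper index labels the branch. The function $V$ is convex, and its coefficients add up to $2$.

Perform the gauge transformation $\tau=\sigma^1\sigma^2$ and then exchange the two replicas. This preserves the conditional law and changes the sign of $\Lambda$. Hence $\Lambda$ has conditional mean zero, and (2.7) gives $\nu(\Lambda^2)\le\nu(\Omega)$. The claim follows from (A1). $\square$

We now bound $\kappa[p]$ from below, uniformly over step paths. In the two-spin model of section 5, discard the terms of zero variance. Add a level $0$ coupling $J\sigma_u\sigma_v$ and, at each level, a term with $A=\emptyset$, all with variance $x\in(0,1]$. Then

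$$
F=q_uq_v-p^{12}(q_u+q_v)+(p^{12})^2
$$

is an admissible choice of $\Gamma$, and $H\to\kappa[p]$ as $x\to0$. The coefficient of $J$ in $\Lambda$ is $\chi/x$, where $\chi=\sigma_u^1\sigma_v^1-\sigma_u^2\sigma_v^2$.

Let $\mu$ be the smallest of the four Gibbs probabilities of $(\sigma_u,\sigma_v)$, given all the variables on one branch. By Parseval's identity, the Gibbs variance of $t\sigma_u\sigma_v+a\sigma_u+b\sigma_v$ is at least $4\mu t^2$.

As in (3.7), the Hessian of $Y_j$ dominates $\mathbb E_j\nabla^2Y_r$ on the variables of $Y_j$. Hence (A2) gives $\nabla^2V\ge k\,e_Je_J^T$. Here $e_J$ is the coordinate vector of $J$, and $k/8$ is a convex combination of the variables $\mathbb E_j\mu$ on the two branches. In particular $k\le2$.

The first inequality in (2.7), combined with (A1) and the Cauchy–Schwarz inequality, yields

$$
4H\ge\nu\Big(\frac{\chi^2k}{1+xk}\Big)\ge\frac{\nu(|\chi|)^2}{(1+2x)\,\nu(1/k)} .
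$$

Put $B=\nu(1/\mu)$. Jensen's inequality gives $\nu(1/k)\le B/8$ and $\nu(|\chi|)\ge2\nu(\mu)\ge2/B$. Thus

$$
H\ge\frac8{(1+2x)B^3}.
$$

Finally, $1/\mu\le4\exp(2|J|+2|h_u|+2|h_v|)$, where $h_u$ and $h_v$ are the total fields. Under $\nu$ the coupling $J$ keeps its Gaussian law. Each $Y_j$ is 1-Lipschitz in each field, so a Gaussian shift at each level gives

$$
\nu(e^{th_u})\le\exp\{\beta^2(t^2/2+|t|)\}.
$$

Therefore $B\le C$. Letting $x\to0$, we obtain $\kappa[p]\ge8/C^3$ for every step path, and hence $\kappa(\beta)>0$.
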